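\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[headings]{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\cS}{{\mathscr S}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\fw}{{\mathfrak w}}
\newcommand{\Qbar}{\overline{\bQ}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmMAIN}{Theorem}

\begin{document}

\title[The section conjecture on a dense open subset]{The section conjecture on a dense open subset, in all dimensions, over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
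\maketitle

\begin{quotation}
\noindent \small {\bf Abstract} --- Every smooth projective variety $X$ over a totally real number field $k$ has a dense Zariski open subset whose Galois sections are in bijection with $X(k)$. The proof combines the $p$-adic section conjecture for curves, potential automorphy along a complete curve in a Hilbert modular variety, and a $p$-adic refinement of Artin's elementary fibrations.
\end{quotation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A \textbf{Galois section} of a geometrically connected variety $U/k$ is a continuous splitting of the extension
\[
\pi_1(U/k): \qquad 1 \to \pi_1(U_{\bar k}) \to \pi_1(U) \to \Gal_k \to 1.
\]
We write $\cS_{\pi_1(U/k)}$ for the set of $\pi_1(U_{\bar k})$-conjugacy classes of sections. Each rational point $a$ yields a class $s_a$, so there is a map
\[
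\kappa : U(k) \to \cS_{\pi_1(U/k)}.
\]
For a hyperbolic curve over a number field, Grothendieck \cite{Gr} conjectured that $\kappa$ is bijective, apart from the sections attached to rational cusps. He also expected small open subsets of any smooth variety to be anabelian.

Over $p$-adic fields much is known. Koenigsmann \cite{Ko} proved the birational form of the conjecture for curves, and Stix \cite{Sx1} extended it to all dimensions. The conjecture itself, for proper curves over $p$-adic fields, is the main theorem of a recent preprint of OpenAI \cite{OAI}.

Over number fields, the known cases with a rational point ultimately rest on a map to an abelian variety of rank zero, see \cite{Sto}, \cite{HS}, \cite{OAI} and \cite{Zh}. For affine curves there is an additional difficulty: the local points of a section might meet the boundary modulo infinitely many primes. For a non-cuspidal birationally liftable section, Stix \cite{Sx3} showed that these primes have density zero. Over a totally real field he also showed that a birational section is geometric if its local points are adelic on every open subset. Hoshi \cite{Ho1}, Bresciani \cite{Br} and Steklov \cite{Ste} obtain geometricity under other hypotheses on the section.

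The following theorem, proved as Theorem \ref{thm:main}, makes no hypothesis on the section or on the arithmetic of the variety.

\begin{thmMAIN}
Let $X$ be a smooth, projective, geometrically connected variety over a totally real number field $k$. There is a dense Zariski open subset $U \subseteq X$ with $U(k) = X(k)$ such that
\[
\kappa : X(k) \to \cS_{\pi_1(U/k)}
\]
is bijective. In particular, $X$ has a rational point if and only if $\pi_1(U/k)$ splits.
\end{thmMAIN}

For curves we prove more: the section conjecture holds for \emph{every} sufficiently small open subset of every curve over $k$, see Theorem \ref{thm:curves}. By Weil restriction, the main theorem also describes the rational points of smooth projective varieties over arbitrary number fields, see Corollary \ref{cor:weil}.

We do not prove the conjecture for projective curves. Over totally real fields, it becomes equivalent to lifting sections to one fixed open subset. The theorem of \cite{OAI} enters only through Lemma \ref{lem:local}~(2), and our result on Selmer sections of curves does not depend on it.

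\smallskip

The closest precedent for the proof is the work of Steklov \cite{Ste} over $\bQ$. Assuming that the representation which the Legendre family attaches to a section is irreducible and finitely ramified, he realizes it in an elliptic curve, following Helm and Voloch \cite{HV}. He then keeps the local points away from the CM fibre $j=0$ and concludes with the norm one torus of \cite{Sx3}. Our argument for curves has the same outline, with two new ingredients. First, we lift the section through a totally real branched cover to a \emph{complete} curve in a Hilbert modular variety, where finite ramification is automatic. (Alp\"oge \cite{Al} used potential modularity on such curves for the effective Mordell problem.) Second, we choose a CM type, depending on $k$, which excludes supersingular reduction at all the relevant primes.

Induction along Artin's elementary fibrations \cite{SGA4} is a familiar way to pass to higher dimensions, compare \cite{CS}. It normally runs into cuspidal sections of the base. We avoid these by constructing fibrations with no rational point in the degenerate locus.

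%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Review of local sections and finite descent}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Curves are smooth and geometrically connected. Let $U$ be a curve over a field $k$ of characteristic $0$, let $X$ be its smooth completion, and let $s$ be a section of $\pi_1(U/k)$. A \textbf{neighbourhood} of $s$ is a finite \'etale cover $U' \to U$ given by an open subgroup that contains $s(\Gal_k)$. We write $X_s$ for the projective limit of the smooth completions $X'$ of all neighbourhoods. If $U$ is hyperbolic, then the $X'$ of genus at least $2$ are cofinal.

We say that $s$ \textbf{belongs to} $x \in X(k)$ if $x$ lifts to $X_s(k)$. Equivalently, $s(\Gal_k)$ fixes a point above $x$ in the normalization of $X$ in the universal cover of $U$. For $x \in U(k)$ this means $s = s_x$, and for a cusp $x$ it means that $s$ is cuspidal at $x$. The relation is preserved by non-constant maps of curves. A section is \textbf{geometric} if it belongs to some point.

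Now let $k$ be a number field and $U$ hyperbolic. Then $\kappa$ is injective, see \cite{Sx2} Chapter 7, and the section conjecture asserts that all sections are geometric. For a place $w$ let $s_w$ be the induced section over $k_w$. We call $s$ a \textbf{Selmer section} if $s_w$ is geometric for all finite $w$.

\begin{lem} \label{lem:local}
Let $s$ be a section of a hyperbolic curve $U$ over a number field $k$.
\begin{enumerate}
\item The section $s_w$ is geometric for every real place $w$.
\item The section $s$ is a Selmer section.
\end{enumerate}
\end{lem}
\begin{proof}
Each $X'$ of genus at least $2$ inherits a section over $k_w$. Every section of a proper curve of genus at least $2$ over $k_w$ comes from a $k_w$-point. This is \cite{Mo} Corollary 3.13 for real $w$ and \cite{OAI} Theorem 1.1 for finite $w$. So the compact spaces $X'(k_w)$ are nonempty, and hence so is their limit $X_s(k_w)$.
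\end{proof}

For a Selmer section we fix, at each finite or real place, a point $x_w \in X(k_w)$ to which $s_w$ belongs. The next lemma is well known, compare \cite{Sx3}.

\begin{lem} \label{lem:stoll}
Let $s$ be a Selmer section. If there is a finite subscheme $Z \subset X$ with $x_w \in Z(k_w)$ for all finite $w$, then $s$ is geometric.
\end{lem}
\begin{proof}
We lift the $x_w$ to $X_s(k_w)$ and project them to some $X'$ of genus at least $2$. The resulting adelic point of $X'$ survives descent under every finite abelian torsor, because it lifts to the twist determined by $s$. Its components at the finite places lie in the preimage $Z'$ of $Z$.

Stoll \cite{Sto} Theorem 8.2 shows that, on a proper curve of positive genus, an adelic point which survives finite abelian descent and lies in a finite subscheme at a set of places of density one is a rational point of that subscheme. Hence the finite sets $Z'(k)$ are nonempty. Any element of their limit is a point of $X_s(k)$.
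\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A complete family with a CM fibre}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

From now on $k \subset \Qbar \subset \bC$ is a totally real number field, and $v$ is a fixed finite place of $k$, of residue characteristic $p$. We choose a totally real Galois extension $F/\bQ$ of degree $n \geq 3$ that contains $k$, and write $\OO$ for its ring of integers. With $i = \sqrt{-1}$ we put
\[
K = F(i), \qquad G = \Gal(K/\bQ(i)), \qquad \Gal(K/F) = \{1,\iota\}.
\]
Then $\Gal(K/\bQ) = G \times \{1,\iota\}$, and
\[
\Phi = (G \setminus \{1\}) \cup \{\iota\}
\]
is a CM type of $K$.

\begin{lem} \label{lem:cm}
Let $A/\Qbar$ be an abelian variety with complex multiplication of type $(K,\Phi)$. Let $\fw$ be a finite place of $\Qbar$ whose restriction $w$ to $k$ splits in $k(i)$. Let $L/k_w$ be a finite extension over which, via $\fw$, the variety $A$ and its endomorphisms are defined and $A$ has good reduction. Then the Frobenius endomorphism $\pi \in K$ of the special fibre does not lie in $F$.
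\end{lem}
\begin{proof}
Let $D \subseteq \Gal(K/\bQ)$ be the decomposition group of $\fw$. As $\iota$ fixes $k$ and moves $i$, the assumption on $w$ gives $\iota \notin D$. Let $q$ be the order of the residue field of $L$. The Shimura--Taniyama formula, \cite{Ta2} Lemme 5, says that
\[
\frac{\mathrm{ord}_\fw(\tau \pi)}{\mathrm{ord}_\fw(q)} = \frac{\#(\Phi \cap D\tau)}{\# D} \qquad \text{for all } \tau \in \Gal(K/\bQ).
\]
If $\pi \in F$, then $\pi^2 = \pi \cdot \iota(\pi) = q$, so $\Phi$ contains exactly half of every coset $D\tau$.

If $D \subseteq G$, then $G$ is a union of such cosets. This gives $n - 1 = n/2$, contrary to $n \geq 3$. If $D \not\subseteq G$, then $\Phi \cap D = (D \cap G) \setminus \{1\}$ has only $\frac12 \#D - 1$ elements, again a contradiction.
\end{proof}

An abelian scheme has \textbf{real multiplication} if it has relative dimension $n$ and is equipped with an action of $\OO$ and an $\OO$-linear polarization. We use the convention $|\infty| = \infty$ for any absolute value.

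\begin{prop} \label{prop:family}
There are a projective curve $Y/\bQ$, an abelian scheme $\cA/Y$ with real multiplication, a finite map $\varphi : Y \to \bP^1_\bQ$, a point $c \in Y(\Qbar)$ and a real number $C > 1$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\varphi(c) = i$, and the action of $F$ on $\cA_c$ extends to complex multiplication of type $(K,\Phi)$.
\item[(ii)] For $z \in \bP^1(\bR)$ with $|z| \geq C$, the fibre $\varphi^{-1}(z)$ consists of $\deg \varphi$ distinct real points.
\item[(iii)] For $z \in \bP^1(k_v)$ with $|z|_v \geq C$, the fibre $\varphi^{-1}(z)$ consists of $\deg \varphi$ distinct $k_v$-points $y$, and none of the $\cA_y$ has potentially good reduction.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E/\bQ$ be an elliptic curve with multiplicative reduction at $p$. The abelian variety $A_1 = E \otimes_{\bZ} \OO$ has a natural polarization by the inverse different of $F$. Let $M/\bQ$ be the fine moduli space of Hilbert--Blumenthal abelian varieties $A$, polarized by the inverse different, with an $\OO$-linear symplectic isomorphism $A[3] \cong A_1[3]$, see \cite{Ra}. It is smooth and geometrically connected of dimension $n$. Its complex points are the quotient of the $n$th power of the upper half plane by the principal congruence subgroup of level $3$ in $\mathrm{SL}_2(\OO)$, where $\tau$ corresponds to $\bC^n/(\OO + \OO\tau)$. The minimal compactification $M^\ast$, the Proj of the ring of modular forms on $M$, is a projective variety over $\bQ$ with finite boundary $M^\ast \setminus M$, see \cite{Ch}.

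The variety $A_1$ defines a point $m_1 \in M(\bQ)$. We choose $\theta \in K$ such that $\sigma(\theta)$ has positive imaginary part for all $\sigma \in \Phi$. Then $(\sigma(\theta))_{\sigma \in \Phi}$ defines a point $m_0$ with complex multiplication of type $(K,\Phi)$, and such a point lies in $M(\Qbar)$.

We cut $M^\ast \times \bP^1$ with $n$ general hypersurfaces of large degree, defined over $\bQ$ and passing through
\[
y_1 = (m_1,0) \qquad \text{and} \qquad c = (m_0,i).
\]
The boundary $(M^\ast \setminus M) \times \bP^1$ has dimension $1 < n$, so the intersection misses it. By Bertini's theorem \cite{AK}, the intersection is a smooth, projective, geometrically connected curve $Y \subset M \times \bP^1$. Let $\cA$ be the pullback of the universal family. The factor $\bP^1$ ensures that the residue field $\bQ(c)$ contains $i$.

\smallskip

Let $W \subseteq Y(k_v)$ be the set of $y$ such that $\cA_y$ does not have potentially good reduction. It contains $y_1$, and we claim that it is open. Fix an odd prime $\ell \neq p$. Then $y \in W$ if and only if inertia has infinite image on $T_\ell(\cA_y)$. The kernel of $\mathrm{GL}_{2n}(\bZ_\ell) \to \mathrm{GL}_{2n}(\bZ/\ell\bZ)$ is torsion free, so this happens if and only if, for some $r$, an inertia element acts trivially on $\cA_y[\ell]$ but not on $\cA_y[\ell^r]$. The Galois module $\cA_y[\ell^r]$ is locally constant in $y$ by Krasner's lemma, which proves the claim.

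By the theorem of Moret-Bailly \cite{MB} Th\'eor\`eme 1.3, applied to the nonempty open sets $Y(\bR)$ and $W \cap Y(\bQ_p)$, there are infinitely many closed points of $Y$ whose residue field is totally real and totally split at $p$, and all of whose $\bQ_p$-points lie in $W$. Let $P$ be a sum of distinct such points with
\[
\deg P \geq 2g(Y) + [\bQ(c):\bQ],
\]
and let $[c]$ be the closed point under $c$. It does not occur in $P$. By Riemann--Roch, evaluation $H^0(Y,\OO_Y(P)) \to \bQ(c)$ is surjective and $P - [c]$ is base point free. So there is a function $\varphi$ with $\varphi(c) = i$ whose polar divisor is exactly $P$.

The map $\varphi$ is \'etale above $\infty$. The fibre above $\infty$ splits completely over $\bR$, and over $k_v$ it splits into points of $W$. The inverse function theorem gives (ii) and (iii) for large $C$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From sections to abelian varieties}
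%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We write $T(A) = \prod_\ell T_\ell(A)$ for the full Tate module. A section $t$ of $Y$ over a field $k'$ makes the Tate module of a geometric fibre of $\cA$ into a $\Gal_{k'}$-module $T(t)$, free of rank $2$ over $\OO \otimes \hat{\bZ}$. If $t = s_y$, then $T(t) \cong T(\cA_y)$.

\begin{prop} \label{prop:modular}
Let $k'$ be a totally real number field and $t$ a section of $Y$ over $k'$. Assume that at every finite place $w$ it is the section of a point $y_w \in Y(k'_w)$, and that one of the $\cA_{y_w}$ does not have potentially good reduction. Then there are a finite extension $k''/k'$ and an abelian variety $B/k''$ with real multiplication such that
\begin{enumerate}
\item[(a)] the commutant of $F$ in $\End(B_{\Qbar}) \otimes \bQ$ is $F$, and
\item[(b)] there is an $\OO$-linear, $\Gal_{k''}$-equivariant injection $T(B) \to T(t)$ with finite cokernel.
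\end{enumerate}
\end{prop}
\begin{proof}
For a prime $\lambda$ of $F$, let $\rho_\lambda$ be the two-dimensional representation over $F_\lambda$ obtained from $T(t)$. Its determinant is the cyclotomic character because of the polarization. Its restriction to the decomposition group at $w$ is the $\lambda$-adic representation of $\cA_{y_w}$.

Since $Y$ is proper and $\cA/Y$ spreads out over some $\bZ[1/N]$, the variety $\cA_{y_w}$ has good reduction for \emph{all} $w \nmid N$. Hence the $\rho_\lambda$ form a weakly compatible system over $F$. Indeed, for $w \nmid N$ the characteristic polynomial of Frobenius has coefficients in $F$ and is independent of $\lambda$, see \cite{Ri} Theorem 2.1.2. At the places of the same residue characteristic as $\lambda$, the representation is de Rham, and it is crystalline if $w \nmid N$. Its Hodge--Tate weights are $\{0,1\}$ at every embedding, because the Lie algebra is free of rank one over $F \otimes k'_w$.

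Each $\rho_\lambda$ is absolutely irreducible over every totally real finite extension of $k'$. Otherwise it would have a finitely ramified de Rham character as a constituent. Over a totally real field, such a character is an integral power of the cyclotomic character times a character of finite order. This is incompatible with Frobenius eigenvalues of absolute value $\sqrt{N(w)}$.

By \cite{BLGGT} Theorem 5.4.1, an irreducible, regular, totally odd, essentially self-dual weakly compatible system over a totally real field becomes automorphic over a finite totally real extension $k''$. In our case we obtain a cuspidal Hilbert newform $f$ over $k''$ of parallel weight $2$ and trivial character, whose Hecke field $F_f$ is contained in $F$.

At a place where $\cA_{y_w}$ is not potentially good, inertia has infinite image under some $\rho_\lambda$ of different residue characteristic. By local-global compatibility \cite{Ca}, \cite{Tay}, the component of $f$ at that place is a twist of the Steinberg representation. So $f$ transfers to a Shimura curve over $k''$, whatever the parity of $[k'':\bQ]$. The Jacobian of that curve has a factor $A_f$ of dimension $[F_f:\bQ]$, with an action of the integers of $F_f$, which realizes the Galois representations of $f$, see \cite{Ca} and compare \cite{Zg} Theorem B. We put
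\[
B = A_f \otimes_{\OO_{F_f}} \OO.
\]
Comparing traces and using irreducibility, we find $V_\lambda(B) \cong \rho_\lambda|_{\Gal_{k''}}$ for every $\lambda$.

In particular, $B$ is not potentially good at some place, so it has no complex multiplication. In characteristic $0$ the commutant of $F$ is either $F$ or a CM field of degree $2n$, and (a) follows.

By the theorems of Faltings, in the form of \cite{Za} \S5, for almost all $\ell$ the Galois module $B[\ell]$ is semisimple with commutant $\End(B)/\ell$. Together with (a), this shows that $B[\lambda]$ is irreducible for almost all $\lambda$. For those $\lambda$, all stable lattices in $V_\lambda(B)$ are homothetic, so $T_\lambda(B)$ is isomorphic to the $\lambda$-part of $T(t)$. For the remaining $\lambda$ the two lattices are commensurable. This gives (b). Finally, $B$ acquires an $\OO$-linear polarization after a finite extension of $k''$, see \cite{Ra} \S1.
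\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On sections of curves}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $V \subset \bP^1_k$ be the complement of $\{\pm i\}$ and of the branch locus of $\varphi$. The polynomial $x^{2n} + p$ has no real root. It has no root in $k_v$ either, because $[k_v:\bQ_p] \leq n$. For a rational number $a$ that is large both in $\bR$ and in $\bQ_p$, the map
\[
R(x) = a(x^{2n} + p)
\]
therefore satisfies $|R| \geq C$ on $\bP^1(\bR)$ and $|R|_v \geq C$ on $\bP^1(k_v)$. We define
\[
U_0 = R^{-1}(V) \subset \bP^1_k.
\]
This curve is hyperbolic, as it omits the $4n$ points above $\pm i$. Proposition \ref{prop:family} (iii) and $C>1$ give
\begin{equation} \label{eq:U0}
U_0(k_v) = \bP^1(k_v).
\end{equation}

\begin{thm} \label{thm:curves}
Let $U/k$ be a curve with a non-constant morphism to $U_0$. Then every Selmer section of $\pi_1(U/k)$ is geometric. By Lemma \ref{lem:local} {\rm (2)}, the section conjecture therefore holds for $U$.
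\end{thm}

Every sufficiently small open subset of a given curve over $k$ has such a morphism.

\begin{proof}
The curve $U$ is hyperbolic because $U_0$ is. Let $h : U \to U_0 \to V$ be the composite with $R$, and extend it to the completions. Let $s$ be a Selmer section with local points $x_w$. The section $s' = h_\ast s$ of $V$ belongs at $w$ to the point
\[
z_w = h(x_w) \in \bP^1(k_w).
\]
By Lemma \ref{lem:stoll}, it suffices to show that the $z_w$ for finite $w$ lie in one finite subscheme of $\bP^1_k$. Whenever a place $\fw$ of $\Qbar$ above $w$ is given, we use it to embed $\Qbar$ in $\bar k_w$.

\medskip

\emph{Step 1: lifting to $Y$.} Let $H \subseteq \pi_1(V)$ be the open subgroup of the \'etale cover $\varphi^{-1}(V) \to V$. Via $s'$, the group $\Gal_k$ acts on the finite set $I = \pi_1(V)/H$. Let $k'/k$ be the Galois extension cut out by this action. At a real place $w$ we have $|z_w| \geq C$. So $z_w$ lies in $V$, and complex conjugation acts on $I$ as it does on $\varphi^{-1}(z_w)$. That action is trivial by Proposition \ref{prop:family} (ii). Hence $k'$ is totally real.

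For $e \in I$ we choose a representative $\delta \in \pi_1(V_{\Qbar})$. Then $\delta^{-1}s'\delta$ maps $\Gal_{k'}$ into $H$, so it induces a section $t_e$ of $Y$ over $k'$.

Let $\fw$ be a finite place of $\Qbar$, with restrictions $w'$ to $k'$ and $w$ to $k$. The group $s'(\Gal_{k_w})$ fixes a point $\tilde z$ above $z_w$ in the normalization of $\bP^1_{k_w}$ in the universal cover of $V_{k_w}$. Its conjugate by $\delta$ fixes $\delta^{-1}\tilde z$. The geometric fundamental group acts transitively on the points above $z_w$, and we conclude:
\begin{enumerate}
\item[($\ast$)] At $w'$, each $t_e$ is the section of a point $y \in Y(k'_{w'})$ above $z_w$. Every point of $Y(\bar k_w)$ above $z_w$ arises in this way from some $e \in I$.
\end{enumerate}

Since $|z_v|_v \geq C$, Proposition \ref{prop:family} (iii) shows that every $t_e$ satisfies the hypotheses of Proposition \ref{prop:modular}. We obtain finitely many abelian varieties $B_e$. We fix an integer $d_1 \geq 1$ that kills the cokernels of all the maps $T(B_e) \to T(t_e)$, and an integer $d_0 \geq 1$ with $d_0\, i \in \End(\cA_c)$. We put $d = d_0d_1$.

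\medskip

\emph{Step 2: avoiding the CM fibre.} We claim that $z_w = i$ holds for no finite place $\fw$, and that $z_w \equiv i \pmod{\fw}$ holds only for $\fw$ above finitely many rational primes.

We spread $\varphi$ out to a finite flat map of smooth proper schemes over $\bZ[1/N]$, with $N$ even, such that $\cA$ extends with its real multiplication. Suppose that $\fw$ falls under one of the following two cases.
\begin{enumerate}
\item[(A)] We have $z_w = i$. Then we put $y = c$.
\item[(B)] We have $w \nmid N$ and $z_w \equiv i \pmod{\fw}$. Then, by finite flatness, we can choose $y \in Y(\bar k_w)$ above $z_w$ with the same reduction as $c$.
\end{enumerate}
In both cases $w$ splits in $k(i)$, because $z_w$ is $k_w$-rational. Over a sufficiently large finite extension $L/k_w$, the varieties $\cA_y$ and $\cA_c$ have good reduction, with $\OO$-linearly isomorphic special fibres. Let $A_0$ be this special fibre and $\pi$ its Frobenius. Lemma \ref{lem:cm} gives $K = F(\pi)$, so that
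\[
i = \alpha + \beta\pi \qquad \text{with } \alpha,\beta \in F.
\]

We choose $e$ corresponding to $y$ as in ($\ast$), put $B = B_e$, and take $L$ large enough to contain the field of definition of $B$. There are $\OO$-linear, $\Gal_L$-equivariant maps
\[
\mu : T(B) \to T(\cA_y), \qquad \nu : T(\cA_y) \to T(B), \qquad \nu\mu = d_1.
\]
So $B$ has good reduction over $L$. Let $B_0$ be its special fibre and $\pi_B$ the Frobenius of $B_0$. The maps $\mu$ and $\nu$ show that $\pi_B$ satisfies the minimal polynomial of $\pi$ over $F$. The element
\[
j = d(\alpha + \beta\pi_B) \in \End(B_0) \otimes \bQ
\]
therefore commutes with $F$ and satisfies $j^2 = -d^2$. The Rosati involution fixes $F$ and acts on $F[\pi_B] \cong K$ by complex conjugation, so $j^\dagger j = d^2$.

We show that $j$ is an endomorphism of $B_0$. Let $\ell$ be any prime. The $\ell$-parts of $\mu$ and $\nu$ come from $\OO$-linear maps between the $\ell$-divisible groups of $B$ and $\cA_y$ over $\OO_L$. If $\ell$ is the residue characteristic, this is Tate's full faithfulness theorem, \cite{Ta1} Theorem 4. On special fibres these maps commute with Frobenius, and hence
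\begin{equation} \label{eq:j}
j = \nu \circ (d_0\, i) \circ \mu \qquad \text{on } B_0[\ell^\infty].
\end{equation}
As $d_0\, i \in \End(A_0)$, the element $j$ is integral at every $\ell$. Thus $j \in \End(B_0)$.

In case (A), the endomorphism $d_0\, i$ is defined on $\cA_y = \cA_c$ over $\OO_L$. Taking $\ell$ to be the residue characteristic in \eqref{eq:j}, we see that $j$ lifts to the $\ell$-divisible group of $B$ over $\OO_L$. By the theorem of Serre and Tate, \cite{Kz} Theorem 1.2.1, and Grothendieck's existence theorem, $j$ lifts to an endomorphism of $B_L$. The lift commutes with $F$ and has square $-d^2$, contrary to Proposition \ref{prop:modular} (a). So case (A) does not occur.

Suppose that case (B) occurs in infinitely many residue characteristics. Then infinitely many of them lead to the same $B$. We extend $B$ to a polarized abelian scheme over a ring of $S$-integers. The graphs of its endomorphisms $j$ with $j^\dagger j = d^2$ all have the same Hilbert polynomial, so these endomorphisms are parametrized by a scheme of finite type. Commuting with $\OO$ and having square $-d^2$ are closed conditions. The closed subscheme they define has points in infinitely many characteristics, and therefore it has a point over $\Qbar$. This again contradicts Proposition \ref{prop:modular} (a), and the claim is proved.

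Conjugating $\fw$ by an element of $\Gal_k$ that moves $i$, we obtain the same claim for $-i$.

\medskip

\emph{Step 3: the norm one torus.} Here we follow \cite{Sx3}. The function $u = (z-i)/(z+i)$ is a unit on $V_{k(i)}$. Pulling back its Kummer class by $s'$, we obtain
\[
\xi \in H^1\big(k(i),\hat{\bZ}(1)\big) = \varprojlim_m\, k(i)^\times/(k(i)^\times)^m.
\]
Let a bar denote the nontrivial automorphism of $k(i)/k$. We have $u\bar u = 1$, and $s'$ is defined over $k$, so $\xi\bar\xi = 1$.

By Step 2 we have $z_w \neq \pm i$, so the localization of $\xi$ at a finite place of $k(i)$ above $w$ is the Kummer class of $u(z_w)$. Thus the valuations of $\xi$, which a priori lie in $\hat{\bZ}$, are integers. By Step 2 again, almost all of them are zero. If $m_0$ is the class number of $k(i)$, it follows that
\[
\xi^{m_0} = b\,\varepsilon \qquad \text{with } b \in k(i)^\times \text{ and } \varepsilon \in \OO_{k(i)}^\times \otimes \hat{\bZ}.
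\]
Hence $\xi^{2m_0} = (b/\bar b)(\varepsilon/\bar\varepsilon)$. Since $k(i)$ is a CM field, $\varepsilon/\bar\varepsilon$ is a root of unity. So $\xi^{2m_0}$ is the class of an element $b' \in k(i)^\times$.

The multiplicative group of a finite completion of $k(i)$ injects into its profinite completion. Therefore $u(z_w)^{2m_0} = b'$ at every finite place of $k(i)$. This equation confines the $z_w$ to a finite subscheme of $\bP^1_k$, as required.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{On sections in higher dimensions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

An \textbf{elementary fibration} over $S$ is the complement, in a smooth projective family of curves over $S$, of a divisor that is finite \'etale over $S$. We call this divisor the boundary. The following refinement of Artin's construction loses no $k_v$-point of the total space or of the base.

\begin{prop} \label{prop:fibration}
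Let $X/k$ be smooth, projective and geometrically connected of dimension $r \geq 2$, and let $\Delta \subsetneq X$ be closed with $\Delta(k_v) = \emptyset$. There are dense open subsets $X_1 \subseteq X \setminus \Delta$ and $S \subseteq \bP^{r-1}_k$ with
\[
X_1(k_v) = X(k_v), \qquad S(k_v) = \bP^{r-1}(k_v),
\]
and an elementary fibration $f : X_1 \to S$ whose boundary has no $k_v$-point.
\end{prop}
\begin{proof}
We give $\Delta$ the reduced structure. Let $L$ be the compositum of all extensions of $k_v$ of degree less than $r$. It is a finite Galois extension of $k_v$.

We embed $X$ in $\bP^N$ and choose an extension $k_1/k$ in which $v$ is inert, of degree larger than $N$ and prime to $[L:k_v]$. For linearly independent $\omega_0,\ldots,\omega_N \in k_1$, consider the form
\begin{equation} \label{eq:Q}
Q = N_{k_1/k}(x_0\omega_0 + \cdots + x_N\omega_N).
\end{equation}
Both $k_1 \otimes_k L$ and $k_1 \otimes_k k(X)$ are fields. So $X^\circ = X \setminus \{Q = 0\}$ is a dense affine open subset with $X^\circ(L) = X(L)$.

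Let $\sigma = (\sigma_0,\ldots,\sigma_{r-1})$ be a tuple of sections of $\OO_X(m \deg Q)$. For $b \in \bP^{r-1}$, let $C_b \subseteq X$ be cut out by the $r-1$ linear equations which say that $\sigma(x)$ lies on the line $b$. We call a geometric point $x \in C_b$ \emph{bad} in either of the following cases:
\begin{itemize}
\item $x \notin \Delta$, and the differentials of the equations are dependent at $x$;
\item $x \in \Delta$, unless $\Delta$ is a smooth divisor at $x$ and the differentials are independent on its tangent space.
\end{itemize}

\smallskip

\emph{Step 1: for $m$ large and $\sigma$ general, every $C_b$ has fewer than $r$ bad points.} Fix $b$ and $x$, and count the conditions on the $1$-jets of the $r-1$ equations for $x$ to be a bad point of $C_b$. There are $r+1$ conditions if $x \notin \Delta$. There are $r$ conditions if $\Delta$ is a smooth divisor at $x$. There are $r-1$ conditions on the rest of $\Delta$, which has dimension at most $r-2$. In each case the number of conditions exceeds the dimension of the stratum in which $x$ moves.

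For $m$ large, the sections separate $1$-jets at any $r$ distinct points. So the tuples $\sigma$ for which a given $C_b$ has $r$ distinct bad points have codimension at least $r$. As $b$ moves in dimension $r-1$, the assertion follows. By Bertini's theorem, a general $\sigma$ also has a finite \'etale base locus $Z$ disjoint from $\Delta$.

\smallskip

\emph{Step 2: there is a morphism $g : X^\circ_{k_v} \to \mathbb{A}^{r-1}_{k_v}$ such that all $x \in X(L)$ satisfy}
\begin{enumerate}
\item[($\dagger$)] $g$ is smooth at $x$, and $g(x) \notin k_v^{r-1}$ if $x \in \Delta$.
\end{enumerate}
For a single $x$, we obtain ($\dagger$) by prescribing the $1$-jet of $g$ at the underlying closed point. If $x \in \Delta$, this uses that the residue field of that point is larger than $k_v$. For a given $g$, condition ($\dagger$) defines an open, $\Gal(L/k_v)$-stable subset of the profinite space $X(L)$. Hence there are a finite partition of $X(L)$ into Galois stable, open and closed subsets $\Omega_a$, and morphisms $g_a$ over $k_v$ which satisfy ($\dagger$) on $\Omega_a$.

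By the $p$-adic Weierstrass theorem \cite{Ka}, the characteristic function $\chi_a$ of $\Omega_a$ is a uniform limit on $X(L)$ of regular functions on $X^\circ_L$. Averaging a good approximation over $\Gal(L/k_v)$, we find a regular function $e_a$ on $X^\circ_{k_v}$ with $|e_a - \chi_a| \leq \epsilon < 1$ on $X(L)$.

Replacing $e_a$ by $3e_a^2 - 2e_a^3$ improves this bound to $\epsilon^2$. It also multiplies the differential $de_a$ by $6e_a(1-e_a)$, which has absolute value at most $\epsilon$. By iterating, we make both $e_a - \chi_a$ and $de_a$ uniformly as small as we please. The $1$-jet of
\[
g = \sum_a e_a g_a
\]
is then uniformly close to that of $g_a$ on the compact set $\Omega_a$. So $g$ satisfies ($\dagger$) everywhere on $X(L)$.

\smallskip

\emph{Step 3: conclusion.} For any large $m$ we may write $g = (\sigma_1/\sigma_0,\ldots,\sigma_{r-1}/\sigma_0)$ with $\sigma_0 = Q^m$. Since $X(L)$ is compact, it is a $v$-adically open condition on $\sigma$ that $\sigma_0$ has no zero on $X(L)$ and that the quotients $\sigma_j/\sigma_0$ satisfy ($\dagger$) there. So we may replace $\sigma$ by a $k$-rational tuple which has these properties and is general in the sense of Step 1. In particular, $Z(k_v) = \emptyset$.

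Let $b \in \bP^{r-1}(k_v)$. The bad points of $C_b$ form a $\Gal_{k_v}$-stable set with fewer than $r$ elements, so they lie in $X(L)$. But a point $x \in C_b(L)$ maps to the $k_v$-rational point $b$. By ($\dagger$), it lies outside $\Delta$ and the map is smooth at $x$. Thus $C_b$ has no bad point at all.

Let $S \subseteq \bP^{r-1}_k$ be the set of $b$ for which $C_b$ has no bad point. It is open because $X$ is proper, and we have just seen that it contains $\bP^{r-1}(k_v)$. Over $S$ the $C_b$ form a smooth projective family of curves. They are geometrically connected, being complete intersections of ample divisors. The constant divisor $Z \times S$ and the intersection of the family with $\Delta \times S$ are disjoint and finite \'etale over $S$, and they have no $k_v$-point. Their complement is the open subset
\[
X_1 = \{x \in X \setminus (Z \cup \Delta) \ ; \ \sigma(x) \in S\}
\]
of $X$, which contains $X(k_v)$.
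\end{proof}

We can now prove the theorem of the introduction, in a form suited to induction.

\begin{thm} \label{thm:main}
Let $k$ be a totally real number field and $v$ a finite place of $k$. Let $X/k$ be a smooth, projective, geometrically connected variety, and let $\Delta \subsetneq X$ be closed with $\Delta(k_v) = \emptyset$. There is a dense open subset $U \subseteq X \setminus \Delta$, an iterated elementary fibration with hyperbolic fibres, such that $U(k_v) = X(k_v)$ and
\[
\kappa : X(k) = U(k) \to \cS_{\pi_1(U/k)}
\]
is bijective.
\end{thm}
\begin{proof}
We argue by induction on $r = \dim X$, the case $r = 0$ being trivial. A form as in \eqref{eq:Q} gives a dense affine open $X^\circ \subseteq X$ that contains $X(k_v)$. Let $g_1,\ldots,g_m$ be non-constant generators of its coordinate ring. We enlarge $\Delta$ by $X \setminus X^\circ$ and by the sets $g_j^{-1}(\bP^1 \setminus U_0)$. By \eqref{eq:U0}, we still have $\Delta(k_v) = \emptyset$. Now there is an immersion
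\begin{equation} \label{eq:immersion}
(g_1,\ldots,g_m) : X \setminus \Delta \to U_0^m.
\end{equation}
Since $\kappa$ is injective for $U_0$, it is injective for every dense open subset of $X \setminus \Delta$. It remains to arrange surjectivity.

If $r = 1$, we take $U = X \setminus \Delta$. This curve dominates $U_0$ and has no rational cusp, so $\kappa$ is surjective by Theorem \ref{thm:curves}.

Let $r \geq 2$, and let $f : X_1 \to S$ be as in Proposition \ref{prop:fibration}. The induction hypothesis, applied to $\bP^{r-1}$ and the complement of $S$, provides an open $S' \subseteq S$ with $S'(k_v) = \bP^{r-1}(k_v)$ for which $\kappa$ is bijective. We set
\[
U = f^{-1}(S').
\]
Then $U(k_v) = X(k_v)$. By \eqref{eq:immersion}, on each fibre of $U \to S'$ one of the $g_j$ is a non-constant map to $U_0$. In particular the fibres are hyperbolic, and $U$ is an iterated elementary fibration with hyperbolic fibres. For $b \in S'(k)$ with fibre $U_b$, the homotopy sequence
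\[
1 \to \pi_1(U_{b,\bar k}) \to \pi_1(U) \to \pi_1(S') \to 1
\]
is therefore exact, see \cite{Ho2} Proposition 2.4.

Let $s$ be a section of $\pi_1(U/k)$. After conjugating $s$ by an element of $\pi_1(U_{\bar k})$, we have $f_\ast s = s_b$ for some $b \in S'(k)$. By exactness, the preimage of $s_b(\Gal_k)$ in $\pi_1(U)$ is $\pi_1(U_b)$. So $s$ is a section of the curve $U_b/k$. This curve dominates $U_0$, and it has no rational cusp because the boundary of $f$ has no $k_v$-point. Theorem \ref{thm:curves} gives $s = s_a$ for some $a \in U_b(k)$.
\end{proof}

The first corollary is a global counterpart of the description in \cite{Sx1} of the birationally liftable sections over $p$-adic fields. Here lifting to a single open subset is enough.

\begin{cor} \label{cor:lift}
Let $X/k$ and $U$ be as in Theorem \ref{thm:main}. For a section $s$ of $\pi_1(X/k)$ the following are equivalent.
\begin{enumerate}
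\item[(a)] The section $s$ comes from a point of $X(k)$.
\item[(b)] The section $s$ lifts to a section of $\Gal_{k(X)} \to \Gal_k$.
\item[(c)] The section $s$ lifts to a section of $\pi_1(U/k)$.
\end{enumerate}
\end{cor}
\begin{proof}
Compatible roots of a regular system of parameters at $a \in X(k)$ give a lift of $s_a$ to $\Gal_{k(X)}$, as in \cite{Sx1}. So (a) implies (b). Clearly (b) implies (c), and (c) implies (a) by Theorem \ref{thm:main}.
\end{proof}

\begin{cor} \label{cor:weil}
Let $X$ be a smooth, projective, geometrically connected variety over an arbitrary number field $k_1$. The Weil restriction of $X$ to $\bQ$ has a dense open subset $U$ such that $\kappa$ induces a bijection
\[
X(k_1) \to \cS_{\pi_1(U/\bQ)}.
\]
\end{cor}
\begin{proof}
The Weil restriction is smooth, projective and geometrically connected over $\bQ$, and its set of rational points is $X(k_1)$. We apply Theorem \ref{thm:main} to it.
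\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
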